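\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ph}{\varphi}

\title{Exact Equilibria with Imperfectly Transferable Utility in Polynomial Time:\\ An Approach via Convex Optimization Gates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time algorithm for computing \emph{exact} competitive equilibria in markets for indivisible items with gross substitutes valuations, when the cost of paying for an item is an arbitrary increasing piecewise-linear function of its price that may depend on both the agent and the item. This yields polynomial-time algorithms for the worker-optimal core allocation in the job market of Kelso and Crawford, for equilibria in trading networks with taxes and commissions, and for envy-free rent division, all with piecewise-linear data. For the last problem, Arunachaleswaran, Barman and Rathi gave an FPTAS and proved membership in $\mathrm{PPAD}\cap\mathrm{PLS}$.

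Like Filos-Ratsikas, Hansen, H{\o}gh and Hollender, we use a convex program as a gate in a piecewise-linear circuit, whose output has its intended meaning only at a fixed point. We wire the gate so that the circuit is a contraction, and we show that polynomially many such circuits suffice to reach an equilibrium.
\end{abstract}

\section{Introduction}

Markets for indivisible items are well understood computationally when utility is \emph{transferable}, that is, when a unit of money is worth the same to everybody. If the valuations are gross substitutes, the equilibrium prices minimize a convex function and can be found in polynomial time \cite{MT03,PLW20}.

The classical models of the area do not make this assumption. In the job market of Kelso and Crawford \cite{KC82}, a worker's utility is an arbitrary increasing function of her salary, and this function may depend on the firm. The same generality appears in two-sided matching \cite{DG85}, in rent division \cite{ADG91}, and in trading networks with frictions \cite{FJJT19}. Utility in these models is \emph{imperfectly transferable}. Equilibria still exist, but they need not maximize welfare, and the convex program is lost.

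When the utilities are piecewise-linear, equilibria can be described by rational numbers. \emph{Can they be computed in polynomial time?} The question is best documented for rent division, where Arunachaleswaran, Barman and Rathi \cite{ABR22} gave an FPTAS, placed the exact problem in $\mathrm{PPAD}\cap\mathrm{PLS}$, and left its polynomial-time solvability open. For Kelso--Crawford markets with general gross substitutes firms, we know of no algorithm whose running time is polynomial even in the number of bits of accuracy.

We answer the question affirmatively. Consider a set $E$ of items and a set $N$ of agents. Agent $i$ has a gross substitutes valuation $v_i$, given by a value oracle, and for each item $e$ a \emph{cost function} $\ph_{ie}$, which is continuous, strictly increasing and piecewise-linear. At prices $p$, her utility for a bundle $X$ is
\[
v_i(X)-\sum_{e\in X}\ph_{ie}(p_e).
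\]
A \emph{competitive equilibrium} consists of prices $p\ge 0$ and disjoint bundles such that every agent gets a utility-maximizing bundle and every unallocated item has price zero.

\begin{theorem}\label{thm:main}
Every such market has a competitive equilibrium whose prices are coordinatewise maximum among all competitive equilibria. It can be computed exactly in deterministic polynomial time.
\end{theorem}

The existence statement is in essence classical \cite{KC82,DG85}. Our contribution is the algorithm.

\subsection{A Tool for Polynomial-Time Solvability: The Welfare Gate}

Filos-Ratsikas, Hansen, H{\o}gh and Hollender \cite{FHHH} showed that a convex program can serve as a gate in a piecewise-linear circuit. The inputs of the gate may depend on its own output, and the construction has to be correct only at a fixed point. In this way a problem that is not convex can be assembled from convex parts. Their \emph{linear-OPT-gate} has become a standard tool for proving membership in PPAD (see, e.g., \cite{BCS26,HLN26}).

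Our algorithm has a similar structure. Our \emph{welfare gate} solves the convex program of a market with transferable utility. We feed the non-transferable part of each payment back into the gate as a correction to the valuations. A fixed point of the resulting circuit is then an exact equilibrium with imperfect transfers. The gate is Lipschitz, so if all slopes are close to $1$, the circuit is a contraction and its fixed point is easy to compute.

In general the slopes may differ by exponential factors. To deal with this, we follow a canonical increasing curve of equilibrium prices, which can have superpolynomially many linear pieces. The direction of the curve is given by certain products of slopes, and these products are monotone along it. While they change by a small factor only, each agent's items fall into clusters that do not interact. After each cluster is rescaled, all slopes are close to $1$. A single contracting circuit therefore lets us jump over arbitrarily many pieces of the curve.

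\subsection{Applications of the Welfare Gate}

Table~\ref{tab} lists our applications. All utility and cost functions in it are piecewise-linear, with any number of pieces and arbitrary nonzero slopes.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
Problem & Earlier algorithms & Exact, in P\\ \hline
Kelso--Crawford job matching & pseudo-polynomial approximation \cite{KC82} & Theorem~\ref{thm:kc}\\
 & exact for transferable utility \cite{MT03,PLW20} & \\ \hline
Trading networks with frictions & exact without frictions \cite{CEV21} & Theorem~\ref{thm:net}\\ \hline
Envy-free rent division & FPTAS; in $\mathrm{PPAD}\cap\mathrm{PLS}$ \cite{ABR22} & Theorem~\ref{thm:rent}\\
 & exact for boundedly many slopes \cite{ABR22,Vel22} & \\ \hline
\end{tabular}
\caption{Summary of results. See also the discussion of one-to-one markets below.}\label{tab}
\end{table}

\subsubsection{Main Previous Approaches}

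\paragraph{Discrete price adjustment.} The process of \cite{KC82} raises salaries in fixed increments and obtains a core allocation in the limit. Its number of rounds is inversely proportional to the increment.

\paragraph{Continuous price adjustment.} For unit-demand agents, one can move prices in a direction that preserves envy-freeness and change the matching whenever necessary \cite{AG90,ADG91}. An inductive method for general utilities is given in \cite{AJM16}. The direction comes from a matching with an extremal product of slopes. The FPTAS of \cite{ABR22} uses this product as a potential, after rounding the slopes so that it takes few values. Our potential is a descendant of theirs, but we do not round the slopes.

Polynomial running times have been stated for price-adjustment procedures in one-to-one markets by Farooq \cite{Far08} and by D\"utting, Henzinger and Weber \cite{DHW15}, whereas the later work on rent division treats the question as open. We have not verified those analyses and we do not use them. Proposition~\ref{prop:long} shows that a continuous path of envy-free prices may be forced through superpolynomially many matchings. Neither paper treats general gross substitutes valuations, so Theorem~\ref{thm:main} goes beyond both in any case.

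\paragraph{Other ingredients.} Our curve consists of prices that remain in equilibrium whichever item is removed. This notion comes from fair division with a secretive agent \cite{FHM19}. With transferable utility such prices are marginal welfares, as in \cite{GS99}. Grouping items by gaps in their rates of change resembles the layered steps of Vavasis and Ye \cite{VY96}. Another member of $\mathrm{PPAD}\cap\mathrm{PLS}$, the colorful Carath\'eodory problem \cite{MMSS17}, was very recently given a randomized polynomial-time algorithm \cite{CC26}. We do not use that result.

\subsection{The Welfare Gate vs the Linear-OPT-gate}

Our gate resembles that of \cite{FHHH} in principle, but not in its implementation. The linear-OPT-gate handles a wide class of convex programs, and it may output any optimal solution. It is simulated with auxiliary fixed point variables, which leads to membership in PPAD. The welfare gate handles one family of programs, chosen so that the optimal solution is unique and has a small Lipschitz constant. We evaluate it directly. The paper \cite{FHHH} also proves PPAD-membership for rental harmony with preferences that may depend on the whole vector of rents. It does not consider matching markets, or polynomial-time solvability of rent division.

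\subsection{Organization of the Paper}

Section~\ref{sec:prelim} collects definitions and the known facts that we use. Section~\ref{sec:gate} develops the gate and proves our main technical theorem. Sections~\ref{sec:ce}--\ref{sec:rent} contain the applications, and Section~\ref{sec:concl} lists open problems.

\section{Preliminaries}\label{sec:prelim}

We write $q(X)=\sum_{e\in X}q_e$, and $\chi_X$ for the indicator vector of $X$. The \emph{size} of a rational number is the larger of the bit lengths of its numerator and denominator. A rational of size at most $L$ can be recovered in polynomial time, by continued fractions, from any approximation with error less than $2^{-2L-1}$ \cite{GLS88}.

A \emph{cost function} is a continuous function $\R\to\R$ with finitely many linear pieces, all of positive slope, which are listed explicitly. Valuations take values in $\Z\cup\{-\infty\}$ and are given by value oracles. We let $\ell$ bound the size of all slopes, intercepts, breakpoints and finite values. ``Polynomial'' means polynomial in $\ell$ and in the numbers of agents, items and pieces.

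\subsection{Gross substitutes and valuated matroids}

A valuation $v$ on $2^E$, with $v(\emptyset)$ finite, is \emph{gross substitutes} if for all $X,Y\subseteq E$ and $e\in X\setminus Y$,
\[
v(X)+v(Y)\le\max\Big\{v(X-e)+v(Y+e),\ \max_{f\in Y\setminus X}\big(v(X-e+f)+v(Y+e-f)\big)\Big\}.
\]
This is M$^\natural$-concavity. For finite valuations it is equivalent to the condition of Kelso and Crawford \cite{FY03}.

A \emph{valuated matroid} of rank $r$ is a function $\omega$ from the $r$-subsets of $E$ to $\R\cup\{-\infty\}$, not identically $-\infty$, such that for all $X,Y$ and $e\in X\setminus Y$ there is an $f\in Y\setminus X$ with
\[
\omega(X)+\omega(Y)\le\omega(X-e+f)+\omega(Y+e-f).
\]
The sets of finite value are its \emph{bases}. It is given by a value oracle and one base. We use the following standard facts \cite{DW92,Mur96,Mur03}.

\begin{itemize}
\item[(V1)] For $q\in\R^E$, the maximizers of $\omega(X)-q(X)$ are the bases of a matroid. A base is a maximizer if and only if no single exchange improves it. A maximizer can be found in polynomial time.
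\item[(V2)] A linear function on the bases of a matroid is a valuated matroid. Valuated matroids are closed under positive scaling, subtraction of linear functions, and direct sums. For a base $B$ and $C\subseteq E$, the function $Y\mapsto\omega(Y\cup(B\setminus C))$ on the $|B\cap C|$-subsets of $C$ is a valuated matroid.
\item[(V3)] For valuated matroids $\omega_i$ and $q\in\R^E$, the function
\[
\Omega(x)=\max\Big\{\sum_i\big(\omega_i(X_i)-q(X_i)\big):\sum_i\chi_{X_i}=x\Big\}\qquad(x\in\Z^E)
\]
is M-concave. That is, if $\Omega(x)$ and $\Omega(y)$ are finite and $y_g>x_g$, then there is a $u$ with $y_u<x_u$ and $\Omega(y)+\Omega(x)\le\Omega(y-\chi_g+\chi_u)+\Omega(x+\chi_g-\chi_u)$. A point of finite value maximizes $\Omega$ if no step $x\mapsto x-\chi_f+\chi_g$ improves it.
\item[(V4)] Valuated matroid intersection finds in polynomial time a partition of a given set into bases $X_i$ of the $\omega_i$ that maximizes $\sum_i\omega_i(X_i)$, or reports that none exists. The augmenting-path algorithm only compares signed sums of polynomially many oracle values. It can therefore be run exactly, using products, when the values are logarithms of positive rationals.
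\item[(V5)] If $v$ is gross substitutes on $E$ and $E'$ is a set of at least $|E|$ new items, then $Z\mapsto v(Z\cap E)$ is a valuated matroid on the $|E|$-subsets of $E\cup E'$.
\end{itemize}

We also use the greedy property of matroids. For weights $w$ and any $\theta$, a minimum-weight base minimizes, and a maximum-weight base maximizes, the size of the intersection with $\{e:w_e>\theta\}$. The set of minimum-weight bases depends only on the order of the weights.

\subsection{Secretive prices}

\begin{definition}
A \emph{spare-item market} has a set $E$ of $m\ge2$ items with a distinguished item $o$, and agents $i\in N$ with valuated matroids $\omega_i$ and cost functions $\ph_{ie}$. The ranks sum to $m-1$. An \emph{$e$-allocation} is a partition $X=(X_i)_{i\in N}$ of $E\setminus\{e\}$ in which $X_i$ is a base of $\omega_i$. We require that an $e$-allocation exists for every $e$.

For $p\in\R^E$, let $D_i(p)$ be the set of bases that maximize $\omega_i(X)-\sum_{f\in X}\ph_{if}(p_f)$. The vector $p$ \emph{supports} $X$ if $X_i\in D_i(p)$ for all $i$. It is \emph{secretive} if it supports an $e$-allocation for every $e\in E$.
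\end{definition}

By (V1) and (V4), we can test in polynomial time whether a rational vector is secretive and, if it is, find the supported allocations.

\section{A Tool for Polynomial-Time Solvability: The Welfare Gate}\label{sec:gate}

All of our applications follow from the next theorem, which we prove in this section.

\begin{theorem}\label{thm:core}
Consider a spare-item market in which the leftmost piece of every cost function has slope $1$. For every $t\in\R$ there is exactly one secretive vector $p(t)$ with $p_o(t)=t$. Each coordinate of $p(t)$ is a continuous, strictly increasing, piecewise-linear function of $t$. Given a rational $t^*$, the vector $p(t^*)$ can be computed in time polynomial in the size of the market and of $t^*$.
\end{theorem}

\subsection{The gate}

\begin{definition}[Welfare gate]
The welfare gate is parameterized by the valuated matroids $\omega_i$ of a spare-item market. It takes an input $c\in\R^{N\times E}$. Its output $G(c)$ is the optimal solution of the following convex program in the variables $q\in\R^E$:
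\begin{center}\underline{Convex Program $\mathcal C$}\end{center}
\[
\min\ \ \sum_{i\in N}\max_X\big(\omega_i(X)-c_i(X)-q(X)\big)+\frac{m-1}{m}\,q(E)\qquad\text{s.t.}\quad q_o=0 .
\]
\end{definition}

Let $W_e(c)$ be the maximum of the welfare $\sum_i(\omega_i(X_i)-c_i(X_i))$ over all $e$-allocations.

\begin{lemma}\label{lem:gate}
Consider the market with valuations $\omega_i-c_i$ in which every cost function is the identity. A vector $q$ is secretive if and only if $q_e+W_e(c)$ does not depend on $e$. In that case $q$ supports every $e$-allocation of maximum welfare. Program $\mathcal C$ has a unique optimal solution, namely the secretive vector
\[
G(c)_e=W_o(c)-W_e(c).
\]
\end{lemma}

\begin{proof}
Absorb $c$ into the valuations, and let $H(q)=\sum_i\max_X(\omega_i(X)-q(X))$. For each $e$,
\begin{equation}\label{eq:weak}
H(q)\ge W_e-q(E)+q_e .
\end{equation}
If $q$ supports some $e$-allocation, then equality holds. If equality holds, then $q$ supports every $e$-allocation of maximum welfare. So $q$ is secretive exactly when \eqref{eq:weak} is tight for all $e$, and then $q_e+W_e$ is constant.

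Conversely, suppose that $q_e+W_e$ is constant. The function $\Omega$ of (V3) has maximum $H(q)$, and it takes a common value $\alpha$ at the points $x^e=\chi_E-\chi_e$. Consider a neighbor $y=x^e-\chi_f+\chi_g$ of finite value, where $f\ne g$. Then $f\ne e$. If $g=e$, then $y=x^f$. Otherwise $y-x^g=2\chi_g-\chi_e-\chi_f$, and the exchange inequality at $g$ gives
\[
\Omega(y)+\Omega(x^g)\le\Omega(x^e)+\Omega(x^f).
\]
In both cases $\Omega(y)\le\alpha$. By (V3), $x^e$ maximizes $\Omega$, so \eqref{eq:weak} is tight for all $e$.

Averaging \eqref{eq:weak} over $e$ shows that the objective of $\mathcal C$ is at least $\frac1m\sum_eW_e$, with equality exactly at the secretive vectors. Exactly one of these has $q_o=0$.
\end{proof}

By (V4), the gate can be evaluated in polynomial time. We now connect its output to its input.

\begin{proposition}\label{prop:feedback}
Let $1\le\kappa_{if}\le1+\frac1{4m}$ for all $i,f$, and define $F(y)=G(c)$ with $c_{if}=(\kappa_{if}-1)y_f$. Then $\|F(y)-F(y')\|_\infty\le\frac12\|y-y'\|_\infty$. Moreover, $F(y)=y$ if and only if $y_o=0$ and $y$ is secretive in the market with valuations $\omega_i$ and cost functions $x\mapsto\kappa_{if}x$.
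\end{proposition}

\begin{proof}
An allocation uses $m-1$ items, so $|W_e(c)-W_e(c')|\le(m-1)\|c-c'\|_\infty$. By Lemma~\ref{lem:gate}, $G$ is $2(m-1)$-Lipschitz, which gives the first claim. For the second, note that
\[
\omega_i(X)-c_i(X)-y(X)=\omega_i(X)-\sum_{f\in X}\kappa_{if}y_f ,
\]
and apply Lemma~\ref{lem:gate}.
\end{proof}

\subsection{The curve of secretive prices}

From now on we fix a market as in Theorem~\ref{thm:core}. We begin with three comparison lemmas.

\begin{lemma}\label{lem:thr}
Let $\omega$ be a valuated matroid. Let $X$ maximize $\omega-q$ and let $X'$ maximize $\omega-q'$. For any $\theta$, the set $S=\{f:q'_f-q_f>\theta\}$ satisfies $|X'\cap S|\le|X\cap S|$.
\end{lemma}

\begin{proof}
Let $w=q'-q$, and let $M_s$ be the matroid of maximizers of $\omega-(q+sw)$. There are $0=s_0<\dots<s_k=1$ such that $M_s$ is constant on each interval $(s_{j-1},s_j)$. Its bases there are the bases of minimum $w$-weight in $M_{s_{j-1}}$, and also the bases of maximum $w$-weight in $M_{s_j}$. Pick one such base $Y_j$ for each $j$. The greedy property gives
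\[
|X\cap S|\ge|Y_1\cap S|\ge\dots\ge|Y_k\cap S|\ge|X'\cap S|.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cmp}
Let $p$ be secretive and let $p'$ support an $e$-allocation. Then $S=\{f:p'_f>p_f\}$ is empty or contains $e$. In particular, of two distinct secretive vectors, one is strictly larger in every coordinate.
\end{lemma}

\begin{proof}
Suppose that $g\in S$ and $e\notin S$. Let $X$ be a $g$-allocation supported by $p$, and let $X'$ be an $e$-allocation supported by $p'$. For every agent $i$ we have $S=\{f:\ph_{if}(p'_f)-\ph_{if}(p_f)>0\}$. Lemma~\ref{lem:thr} gives
\[
|S|=\sum_i|X'_i\cap S|\le\sum_i|X_i\cap S|=|S|-1,
\]
a contradiction. If $p'$ is secretive, this applies to every $e$, so $S$ is $\emptyset$ or $E$.
\end{proof}

For slopes $\lambda_{if}>0$ and an allocation $X$, write $\lambda[X]=\prod_i\prod_{f\in X_i}\lambda_{if}$.

\begin{lemma}\label{lem:prod}
Let $p$ and $p'$ support $e$-allocations $X$ and $X'$, respectively. Suppose that $p_f<p'_f$ for all $f$, and that each $\ph_{if}$ is affine with slope $\lambda_{if}$ on $[p_f,p'_f]$. Put $S_i(\theta)=\{f:\log(\lambda_{if}(p'_f-p_f))>\theta\}$. Then
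\[
\log\frac{\lambda[X]}{\lambda[X']}=\sum_i\int_{\R}\big(|X_i\cap S_i(\theta)|-|X'_i\cap S_i(\theta)|\big)\,d\theta ,
\]
and all the integrands are nonnegative.
\end{lemma}

\begin{proof}
Nonnegativity follows from Lemma~\ref{lem:thr}. Since $|X_i|=|X'_i|$, the $i$th integral equals the sum of $\log(\lambda_{if}(p'_f-p_f))$ over $X_i$ minus the same sum over $X'_i$. Both allocations partition $E\setminus\{e\}$, so the terms $\log(p'_f-p_f)$ cancel in the sum over $i$.
\end{proof}

For a secretive vector $p$, let $\lambda_{if}$ be the right slope of $\ph_{if}$ at $p_f$, and define
\[
\Pi_e(p)=\min\{\lambda[X]:X\text{ is an $e$-allocation supported by }p\},\qquad
\Delta_e(p)=\frac{\Pi_e(p)}{\Pi_o(p)} .
\]
These numbers, and minimizing allocations, can be computed in polynomial time by (V4). We abbreviate $\Pi_e(p(t))$ and $\Delta(p(t))$ to $\Pi_e(t)$ and $\Delta(t)$. We call $t$ a \emph{break time} if some $p_f(t)$ is a breakpoint of some $\ph_{if}$.

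\begin{proposition}\label{prop:curve}
There is a finite set $T$ of rationals, whose sizes are bounded by a fixed polynomial in the input size, such that the following hold.
\begin{itemize}
\item[(a)] For every $t$ there is exactly one secretive vector $p(t)$ with $p_o(t)=t$. The map $p$ is continuous and piecewise-linear, with right derivative $\Delta(t)>0$. For rational $t$, the size of $p(t)$ is polynomial in the input size and the size of $t$.
\item[(b)] Every break time lies in $T$. Each $\Pi_e$ is right-continuous and is constant between consecutive points of $T$. If $(s,s']$ contains no break time, then $\Pi_e(s')\le\Pi_e(s)$.
\item[(c)] In polynomial time we can compute a rational $t_0$, and $p(t)$ for any rational $t\le t_0$.
\item[(d)] Given a rational $t$ and $p(t)$, we can compute in polynomial time a value $\mathrm{next}(t)\in T\cup\{\infty\}$ with $\mathrm{next}(t)>t$, such that $p$ is affine between $t$ and $\mathrm{next}(t)$.
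\end{itemize}
\end{proposition}

\begin{proof}
\emph{Starting.} Choose a rational $\beta$ below all breakpoints, so that $\ph_{if}(x)=x+c_{if}$ for $x\le\beta$. Let $q=G(c)$ and $t_0=\beta-\max_eq_e$. By Lemma~\ref{lem:gate}, $q+t\chi_E$ is secretive for all $t\le t_0$.

\emph{Moving up.} Let $p$ be secretive, and let $X^e$ attain $\Pi_e(p)$. Give agent $i$ the valuated matroid $X\mapsto-\sum_{f\in X}\log\lambda_{if}$ on the bases $D_i(p)$. This defines a spare-item market with $W_e=-\log\Pi_e(p)$. By Lemma~\ref{lem:gate}, the prices $\log\Delta_f(p)$ support every $X^e$ in this market. Thus $X^e_i$ is a base of $D_i(p)$ of minimum weight for the weights $\log(\lambda_{if}\Delta_f)$, and hence also for the weights $\lambda_{if}\Delta_f$. It follows that $p+s\Delta(p)$ supports every $X^e$ for all small $s\ge0$.

\emph{Finitely many pieces.} For each item $f$, the breakpoints of the functions $\ph_{if}$ cut $\R$ into closed intervals. A \emph{type} is a choice of one such interval $I_f$ for each $f$ and one $e$-allocation for each $e$. Let $P$ be the set of vectors in $\prod_fI_f$ that support all the chosen allocations. By (V1), $P$ is a polyhedron defined by polynomially many inequalities of polynomial size. The secretive vectors form the union of these finitely many polyhedra.

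By Lemma~\ref{lem:cmp}, the map $p\mapsto p_o$ is injective on this union. So each nonempty $P$ is the image, under an affine map, of a closed interval $J$ of values of $p_o$. Let $T$ be the set of finite endpoints of all these intervals. They are optimal values of linear programs of polynomial size, and so they have polynomial size.

The union of the intervals $J$ is closed and contains $(-\infty,t_0]$. Each of its points can be moved up, so it is all of $\R$. Hence $p(t)$ exists, is unique, and is continuous and piecewise-linear with right derivative $\Delta(t)$. It is the only point of some $P\cap\{p_o=t\}$, which bounds its size. This proves (a) and (c).

For (d), take the type formed by the minimizers $X^e$ at $p(t)$ and by the intervals $I_f$ that extend to the right of $p_f(t)$. Its polyhedron contains $p(t)+s\Delta(t)$ for small $s\ge0$. A ratio test along this line gives the right endpoint of $J$, which we take as $\mathrm{next}(t)$. If $t$ is a break time, then $t$ is the left endpoint of this $J$, so $t\in T$.

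It remains to prove the claims about $\Pi_e$. Between consecutive points of $T$, the slopes and the supported allocations do not change. The minimizers at time $t$ remain supported slightly after $t$. Conversely, an allocation supported at all times slightly after $t$ is supported at $t$, by continuity. So $\Pi_e$ is right-continuous. Monotonicity follows from Lemma~\ref{lem:prod}.
\end{proof}

\subsection{Construction of the circuit}

Set $\gamma=1/(8m^2)$ and $\delta=\gamma/10$. The procedure $\textsc{Jump}(t,h)$ is given rationals $t$ and $h>0$ together with $p(t)$, and it tries to compute $p(t+h)$. Let $\lambda_{if}$ be the right slopes at $p(t)$, and let $\Delta=\Delta(t)$.

\begin{enumerate}
\item Compute the predicted prices $\hat p=p(t)+h\Delta$, and a base $B_i\in D_i(\hat p)$ for each agent $i$.
\item For each $i$, sort the items by their \emph{rates} $w_{if}=\lambda_{if}\Delta_f$. Cut the list between any two consecutive rates whose ratio exceeds $1+\gamma$. The resulting blocks are the \emph{clusters} of $i$. For a cluster $C$, let $s_{iC}$ be its smallest rate, and put $\kappa_{if}=w_{if}/s_{iC}$ for $f\in C$. Then
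\[
1\le\kappa_{if}\le(1+\gamma)^m\le1+\tfrac1{4m}.
\]
\item For sets $X$ with $|X\cap C|=|B_i\cap C|$ for every cluster $C$ of $i$, define
\[
\hat\omega_i(X)=\sum_C\frac1{s_{iC}}\Big(\omega_i\big((X\cap C)\cup(B_i\setminus C)\big)-\sum_{f\in X\cap C}\ph_{if}(\hat p_f)\Big).
\]
Let $\hat\omega_i(X)=-\infty$ for all other sets. By (V2), $\hat\omega_i$ is a valuated matroid, and $B_i$ is a base. If for some $e$ the $\hat\omega_i$ admit no $e$-allocation, report failure.
\item Let $F$ be the circuit of Proposition~\ref{prop:feedback} for $\hat\omega$ and $\kappa$. Let $L'$ be the bound on the size of $p(t+h)$ from Proposition~\ref{prop:curve}(a). Compute the iterate $y=F^k(0)$, where $k\ge0$ is the least integer with $2^{-k}h\max_f\Delta_f<2^{-2L'-1}$.
\item Round each number $\hat p_f+\Delta_fy_f$ to a rational of size at most $L'$ by continued fractions. If the resulting vector is secretive in the original market and its $o$-coordinate is $t+h$, return it. Otherwise report failure.
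\end{enumerate}

The values of $\hat\omega$ and $\kappa$ have a common denominator $Q$ of polynomial size, and the $j$th iterate has denominator dividing $Q^j$. So \textsc{Jump} runs in polynomial time. By the final test and uniqueness, any vector that it returns is $p(t+h)$.

\subsection{Analysis: The fixed point lies on the curve}

Call $(t,h)$ \emph{quiet} if $(t,t+2h]$ contains no break time and $\Pi_e(t)\le(1+\delta)\Pi_e(t+2h)$ for every $e$.

\begin{proposition}\label{prop:jump}
If $(t,h)$ is quiet, then $\textsc{Jump}(t,h)$ returns $p(t+h)$.
\end{proposition}

\begin{proof}
Write $p^0=p(t)$, $p^1=p(t+h)$ and $p^2=p(t+2h)$. Each $\Pi_e$ is nonincreasing on $[t,t+2h]$ and changes there by a factor of at most $1+\delta$. Hence $|\Delta_f(s)-\Delta_f|\le\delta\Delta_f$ on this interval. Integrating, we find that $p^1$ lies in the box
\[
U=\{x:|x_f-\hat p_f|\le\delta h\Delta_f\text{ for all }f\},
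\]
and that for all $x\in U$ and all $f$,
\begin{equation}\label{eq:box}
\frac{x_f-p^0_f}{h\Delta_f},\quad\frac{p^2_f-p^0_f}{2h\Delta_f}\ \in[1-\delta,1+\delta],
\qquad
\frac{p^2_f-x_f}{h\Delta_f}\in[1-3\delta,1+3\delta].
\end{equation}
In particular, $U$ lies between $p^0$ and $p^2$, where each $\ph_{if}$ is affine with slope $\lambda_{if}$. Fix an agent $i$.

\medskip\noindent\textbf{Step 1: For every cluster $C$, the number $|X\cap C|$ is the same for all $x\in U$ and all $X\in D_i(x)$.}
Let $S$ be the set of items above one of the cuts of agent $i$. Each cluster is a difference of two sets that are of this form, empty, or equal to $E$. So it suffices to prove the claim for $S$. Let $X^0$ and $X^2$ be $o$-allocations attaining $\Pi_o(t)$ and $\Pi_o(t+2h)$.

Every rate in $S$ exceeds every rate outside $S$ by a factor greater than $1+\gamma$, and $(1+\gamma)(1-3\delta)>1+3\delta$. By \eqref{eq:box}, when prices move from $p^0$ to $x$, the cost to agent $i$ of every item in $S$ rises by more than that of every item outside $S$. The same holds from $x$ to $p^2$. Lemma~\ref{lem:thr} gives
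\[
|X^2_i\cap S|\le|X\cap S|\le|X^0_i\cap S| .
\]
Suppose that the two outer terms differ. Apply Lemma~\ref{lem:prod} to $p^0$ and $p^2$. By \eqref{eq:box}, we have $S_i(\theta)=S$ on an interval of length at least $\log\frac{(1+\gamma)(1-\delta)}{1+\delta}$, which exceeds $\log(1+\delta)$. On this interval the integrand is at least $1$. Hence $\Pi_o(t)>(1+\delta)\Pi_o(t+2h)$, contradicting quietness.

\medskip\noindent\textbf{Step 2: Let $A$ be a union of clusters. If $x,x'\in U$ agree on $A$, then}
\[
\{X\cap A:X\in D_i(x)\}=\{X\cap A:X\in D_i(x')\}.
\]
By Step 1, for each $z\in U$, all bases of the matroid $D_i(z)$ meet $A$ in the same number of items. So $D_i(z)$ is the direct sum of its restrictions to $A$ and to $E\setminus A$. Move $z$ along the segment from $x$ to $x'$. The matroid changes at finitely many points. On either side of such a point, its bases are the minimum-weight or the maximum-weight bases of the matroid at that point, for weights that vanish on $A$. This selection does not affect the summand on $A$.

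\medskip\noindent\textbf{Step 3: The true prices give the fixed point.}
Define $y^*$ by $p^1_f=\hat p_f+\Delta_fy^*_f$. Then $y^*_o=0$ and $\|y^*\|_\infty\le\delta h$. Let $X\in D_i(p^1)$ and let $C$ be a cluster. Let $x\in U$ be the vector that equals $p^1$ on $C$ and $\hat p$ elsewhere. Apply Step 2 to $C$ and to $E\setminus C$. Since $D_i(x)$ is a direct sum, we obtain
\[
(X\cap C)\cup(B_i\setminus C)\in D_i(x).
\]
So among the $|B_i\cap C|$-subsets $Y$ of $C$, the set $X\cap C$ maximizes
\[
\omega_i\big(Y\cup(B_i\setminus C)\big)-\sum_{f\in Y}\big(\ph_{if}(\hat p_f)+w_{if}y^*_f\big),
\]
with a finite value. Dividing by $s_{iC}$ and summing over $C$ shows that $X$ maximizes $\hat\omega_i(X)-\sum_{f\in X}\kappa_{if}y^*_f$.

This holds for every agent. So each $e$-allocation supported by $p^1$ is supported by $y^*$ in the market with valuations $\hat\omega_i$ and slopes $\kappa_{if}$. Hence line 3 of \textsc{Jump} does not fail, and $F(y^*)=y^*$ by Proposition~\ref{prop:feedback}. As $F$ is a contraction, $\|F^k(0)-y^*\|_\infty\le2^{-k}h$. The rounding in line 5 therefore recovers $p^1$.
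\end{proof}

\subsection{Analysis: Running time}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
By Proposition~\ref{prop:curve}, it only remains to compute $p(t^*)$ for $t^*>t_0$. Add $t_0$ and $t^*$ to $T$, and let $L$ be a polynomial bound on the sizes of the elements of $T$. Distinct elements of $T$ differ by at least $2^{-2L}$ and by at most $2^{L+1}$.

Start with $t=t_0$, and repeat the following round until $t=t^*$, maintaining $p(t)$ throughout.
\begin{enumerate}
\item Run $\textsc{Jump}(t,h)$ for every power of two $h\in[2^{-2L-2},2^L]$ with $t+h\le t^*$. If some call succeeds, increase $t$ by the largest successful $h$.
\item If $t<t^*$, move along the current piece of the curve to $\min\{\mathrm{next}(t),t^*\}$.
\end{enumerate}
Every round ends at a point of $T$. So all numbers have polynomial size, and a round takes polynomial time.

To count the rounds, put $\sigma_0=t_0$. Let $\sigma_{j+1}$ be the least $s>\sigma_j$ such that $s=t^*$, or $s$ is a break time, or $\Pi_e(\sigma_j)>(1+\delta)\Pi_e(s)$ for some $e$. By Proposition~\ref{prop:curve}(b), this minimum exists and lies in $T$. Call the intervals $[\sigma_j,\sigma_{j+1})$ \emph{epochs}.

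Prices are strictly increasing, so the number of break times is at most the total number $K$ of breakpoints. Between break times, each $\Pi_e$ is nonincreasing and lies in $[2^{-\ell m},2^{\ell m}]$. The number of epochs is therefore
\[
O\big((K+1)\,\ell m^2/\delta\big)=O\big((K+1)\,\ell m^4\big).
\]

Suppose that a round starts at $t\in[\sigma_j,\sigma_{j+1})$, and let $g=\sigma_{j+1}-t$. Both endpoints are in $T$, so $2^{-2L}\le g\le2^{L+1}$. The round therefore tries the power of two $h$ with $g/4\le h<g/2$. The pair $(t,h)$ is quiet, since $t+2h<\sigma_{j+1}$ and each $\Pi_e$ is nonincreasing on the epoch. By Proposition~\ref{prop:jump}, this call succeeds. So the round either leaves the epoch or multiplies $g$ by at most $3/4$. Hence $O(L)$ rounds start in each epoch.
\end{proof}

\subsection{Why jumps are needed}

The next proposition is not used in our proofs. It shows that following equilibrium prices one matching at a time does not give a polynomial bound. Consider $n$ agents who each take one of $n$ items, where agent $i$ wants to minimize $\ph_{ie}(p_e)$. Prices are \emph{envy-free} if some perfect matching gives every agent a best item.

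\begin{proposition}\label{prop:long}
There are instances of polynomial size with affine cost functions, and $k=n^{\Omega(\log n)}$ levels $t_1<\dots<t_k$, such that no matching is envy-free both at some prices with $p_o=t_j$ and at some prices with $p_o=t_{j'}$, for $j\ne j'$.
\end{proposition}

\begin{proof}
We use the lower bound for parametric shortest paths \cite{Car83,MS01} and the standard reduction from shortest paths to assignment. They give $n\times n$ integer matrices $a,b$ with entries of polynomial size such that $\min_\mu\sum_i(a_{i\mu(i)}+sb_{i\mu(i)})$, as a function of $s$, has $k=n^{\Omega(\log n)}$ linear pieces. Choose a rational $s_j$ of polynomial size in the interior of each piece. No matching is optimal at two of these points. Let $A\ge1$ bound all $|a_{ie}|$, $|b_{ie}|$ and $|s_j|$, and the denominators of the $s_j$. Set
\[
\varepsilon=\frac1{32nA^4},\qquad \ph_{ie}(x)=a_{ie}+(1+\varepsilon b_{ie})x,\qquad t_j=s_j/\varepsilon .
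\]
Let $\mu$ be envy-free at prices $p_e=t_j+z_e$ with $z_o=0$. The cost of $e$ to agent $i$ is $t_j+(a_{ie}+s_jb_{ie})+(1+\varepsilon b_{ie})z_e$. Comparing $e$ with $o$, for the holder of $e$ and for the holder of $o$, gives $|z_e|\le8A^2$. Summing the envy-freeness inequalities against an optimal matching shows that $\mu$ is within $16n\varepsilon A^3<1/A$ of optimal at $s_j$. A suboptimal matching loses at least $1/A$, so $\mu$ is optimal at $s_j$.
\end{proof}

\section{Competitive Equilibria and Job Matching}\label{sec:ce}

\subsection{The proof of Theorem~\ref{thm:main}}

\paragraph{Preprocessing.} Let there be $n\ge1$ agents and $d\ge1$ items. Only nonnegative prices matter, so we redefine each cost function continuously to have slope $1$ on $(-\infty,0]$. Add an \emph{auctioneer} with valuation zero and identity cost functions. Add $nd+1$ \emph{dummy} items, for which every cost function is the identity, and let $o$ be one of them. Each of the $n+1$ participants takes exactly $d$ items and values a set at the value of its real items.

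By (V5), these valuations are valuated matroids. Their ranks sum to $(n+1)d$, which is one less than the number of items. An $e$-allocation exists for every $e$, since the auctioneer can take all remaining real items. So this is a spare-item market. We compute $p=p(0)$ by Theorem~\ref{thm:core}, together with a supported $o$-allocation $X$.

\paragraph{Arguing optimality and market clearing.} All dummies have the same price. Indeed, if a dummy $a$ were more expensive than a dummy $b$, then in a supported $b$-allocation the holder of $a$ would prefer $b$. Thus every dummy has price $0$.

For a real item $e$, consider a supported $e$-allocation. The auctioneer holds at least one dummy and does not want to exchange it for $e$, so $p_e\ge0$. If the auctioneer holds $e$ in $X$, she does not want to exchange it for $o$, so $p_e=0$. Finally, any bundle can be padded with free dummies, so the real part of each $X_i$ is optimal for agent $i$. Leaving the auctioneer's items unallocated gives a competitive equilibrium.

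\paragraph{Arguing maximality.} Let $p'$ be the prices of any competitive equilibrium. Give the dummies price $0$, give the unallocated items to the auctioneer, and pad all bundles with dummies other than $o$. This is an $o$-allocation supported by $p'$. Since $p'_o=p_o$, Lemma~\ref{lem:cmp} shows that $p'\le p$. \qed

\subsection{The Kelso--Crawford model}

Each firm $i$ has a gross substitutes production function $v_i$ over sets of workers, and it maximizes output minus salaries. Worker $e$ has utility $u_{ei}(s)$ for working at firm $i$ at salary $s$, and utility $0$ if she is unemployed. Each $u_{ei}$ is continuous and piecewise-linear with positive slopes.

An outcome assigns each worker to at most one firm, at some salary. It is in the \emph{core} if no worker has negative utility, and no firm together with a possibly empty set of workers can choose salaries that make all of them strictly better off.

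\begin{theorem}\label{thm:kc}
The core allocation that is best for all workers simultaneously can be computed in polynomial time.
\end{theorem}

\begin{proof}
Treat the workers as items and the firms as agents. Put $\ph_{ie}=u_{ei}^{-1}$, so that the price of a worker is her utility. In a competitive equilibrium, a firm has to pay more than $\ph_{ie}(p_e)$ to make worker $e$ better off, and it cannot increase its profit in this way. So the equilibrium is in the core.

Conversely, let $p$ be the vector of the workers' utilities in a core outcome. If a firm preferred another set of workers at the salaries $\ph_{ie}(p_e)$, it could raise these salaries slightly and form a blocking coalition. So $p$ is an equilibrium price vector. The claim follows from Theorem~\ref{thm:main}.
\end{proof}

\paragraph{The Demange--Gale model.} Suppose instead that each firm hires at most one worker. Its utility $a_{ie}(s)$ for hiring $e$ at salary $s$ is continuous and piecewise-linear with negative slopes, and its utility for a vacancy is $0$. Take $\ph_{ie}=-a_{ie}\circ u_{ei}^{-1}$, and let $v_i$ be $0$ on sets of size at most one and $-\infty$ elsewhere. The same proof computes the worker-optimal stable outcome. Exchanging the two sides gives the firm-optimal one.

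\section{Trading Networks with Frictions}\label{sec:net}

A trading network has a set $E$ of trades, each with a buyer and a different seller. The network may contain cycles. Agent $i$ buys in the trades $E_i^+$ and sells in the trades $E_i^-$. She has a finite integer value $a_i(\Psi)$ for each $\Psi\subseteq E_i^+\cup E_i^-$. We assume that her preferences are \emph{fully substitutable}, which is equivalent to the function $X\mapsto a_i(X\triangle E_i^-)$ being gross substitutes \cite{HKNOW19}.

If trade $e$ takes place at price $p_e\in\R$, the buyer pays $\beta_e(p_e)$ and the seller receives $\rho_e(p_e)$, where $\beta_e$ and $\rho_e$ are cost functions. This covers, for example, commissions and progressive taxes levied on each trade. An agent's payoff is her value plus her net receipts. An \emph{equilibrium} is a price vector and a set $\Psi\subseteq E$ whose restriction to each agent's trades maximizes her payoff. Existence in a more general model was proved in \cite{FJJT19}.

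\begin{theorem}\label{thm:net}
An equilibrium of such a trading network can be computed in polynomial time.
\end{theorem}

\begin{proof}
Treat each trade as an item. It is executed if its buyer gets it, and it is not executed if its seller gets it. Put $v_i(X)=a_i(X\triangle E_i^-)$ for $X\subseteq E_i^+\cup E_i^-$, and $v_i(X)=-\infty$ otherwise. Let $V$ bound all values $|a_i(\Psi)|$, and choose $R$ of polynomial size with $\beta_e(-R)<-2V$ for all $e$. Give the buyer of $e$ the cost function $x\mapsto\beta_e(x-R)$, and give the seller the cost function $x\mapsto\rho_e(x-R)$. The other cost functions are irrelevant.

Up to a term that does not depend on $X$, the utility of agent $i$ for $X$ at prices $x$ equals her payoff from the trades $X\triangle E_i^-$ at the prices $x_e-R$. Compute a competitive equilibrium by Theorem~\ref{thm:main}. No item is unallocated, because at price zero its buyer would strictly gain by adding it. So the items held by their buyers form an equilibrium set of trades.
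\end{proof}

\section{Envy-Free Rent Division}\label{sec:rent}

There are $n\ge2$ tenants, $n$ rooms and a rational total rent $C$. Tenant $i$ has utility $u_{ie}(x)$ for room $e$ at rent $x$, where $u_{ie}$ is continuous and piecewise-linear with negative slopes. A \emph{solution} is a vector of rents $p\in\R^n$ summing to $C$, together with an assignment that gives every tenant a best room.

\begin{theorem}\label{thm:rent}
A solution can be computed exactly in polynomial time. The rents can be computed without knowing the utilities of one of the tenants.
\end{theorem}

\begin{proof}
Set the last tenant aside. Give each other tenant the rank-one valuated matroid that is zero on all singletons, and the cost functions $\ph_{ie}=-u_{ie}$. This is a spare-item market. Choose $R>|C|/n$ of polynomial size such that $\ph_{ie}(-R)<\ph_{if}(C/n)$ for all $i,e,f$. Redefine each cost function continuously to have slope $1$ on $(-\infty,-R]$, and apply Theorem~\ref{thm:core}.

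The sum of the coordinates of $p(t)$ is a continuous, strictly increasing, piecewise-linear function of $t$, so it equals $C$ for exactly one $t$. The corresponding vector $p$ is the only point in which one of the polyhedra from the proof of Proposition~\ref{prop:curve} meets the hyperplane $p(E)=C$. Hence $t$ is a rational of polynomial size. We find it by bisection and continued fractions.

Some room $f$ has $p_f\ge C/n$. If a room $e$ had $p_e\le-R$, then in a supported $e$-allocation the holder of $f$ would strictly prefer $e$, by the choice of $R$. So all rents exceed $-R$, and $p$ is secretive for the original utilities. Let the last tenant choose a best room $e$, and assign the other rooms by a supported $e$-allocation.
\end{proof}

\section{Conclusion and Future Work}\label{sec:concl}

We used a convex program as a gate inside a contracting circuit, and obtained exact polynomial-time algorithms for several markets with imperfectly transferable utility. Three questions remain.

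First, our running time depends on the bit length of the slopes. Is there a strongly polynomial algorithm? Second, we assume that the pieces of the cost functions are listed explicitly. What happens when exponentially many pieces are described by a circuit, as in the succinct models of \cite{FHHH}? Third, an agent who buys several items adds up their costs. Can the approach handle income effects that depend on her total spending, under the gross substitutes condition?

\end{document}
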